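# Exact dimension of Furstenberg measures under a first moment alone

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu$ be any probability measure on $GL_d(\mathbb R)$ with finite first moment. We prove that every ergodic $\mu$-stationary measure on every flag variety is exact dimensional and satisfies a Ledrappier–Young formula. No discreteness, entropy, irreducibility, proximality or hyperbolicity assumption is made, and the moment condition cannot be weakened. This follows from a theorem on dependent matrix products, which also applies to the laws of arbitrary Oseledets subspaces.

## 1. Introduction

A probability measure $\nu$ on a metric space is *exact dimensional* if $\log\nu(B(x,r))/\log r$ tends to a constant $\dim\nu$ as $r\to0$, for $\nu$-a.e. $x$. The liminf and limsup of this ratio are the *lower* and *upper local dimensions* at $x$.

Put $|g|=\log\max(\|g\|,\|g^{-1}\|)$. A probability $\mu$ on $GL_d(\mathbb R)$ has *finite first moment* if $\int|g|\,d\mu<\infty$. On $SL_d(\mathbb R)$ this is equivalent to $\int\log\|g\|\,d\mu<\infty$. A probability $\nu$ is *stationary* if $\nu=\int g\nu\,d\mu(g)$, and *ergodic* if it is extremal among stationary measures. Its Furstenberg entropy is
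$$h(\mu,\nu)=\iint\log\frac{dg\nu}{d\nu}\,dg\nu\,d\mu(g).$$

### 1.1 Previous results

All the results below assume at least a finite first moment.

* On the projective line, exact dimensionality of the Furstenberg measure is due to Hochman–Solomyak [HS] and Lessa [Le].
* Rapaport [R], building on Feng's theorem for affine systems [F], proved it on projective space for finitely supported, strongly irreducible and proximal $\mu$.
* Ledrappier and Lessa [LL1, Theorem 1.3] proved it on flag varieties for **discrete** $\mu$ with simple Lyapunov spectrum and a unique stationary measure. In [LL2] they proved it for the law of the unstable flag of every discrete $\mu$. For non-discrete $\mu$ they obtain a lower bound on the dimension, and exact dimensionality of certain conditional measures. They state as an open question whether discreteness can be weakened [LL2, §1.3].
* For random $C^{1+\beta}$ diffeomorphisms, Brown and Rodriguez Hertz [BRH] treat ergodic stationary measures whose exponents are all negative. Brown and Lee [BL] treat those whose exponents are all **nonzero**. Both assume that $\mu$ is **discrete with finite Shannon entropy**. Both also have versions for dependent driving processes.
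* Mukherjee [Mu] treats random $C^1$ diffeomorphisms whose exponents are all equal and negative.

To our knowledge, the non-discrete case was open already for Zariski dense measures on $SL_3(\mathbb R)$.

### 1.2 New results

**Theorem A.** *Let $\mu$ be any Borel probability on $GL_d(\mathbb R)$ with finite first moment. Let $M$ be a variety of complete or partial flags in $\mathbb R^d$. Then every ergodic $\mu$-stationary measure $\nu$ on $M$ is exact dimensional.*

*More precisely, let $m(\lambda)$ be the multiplicity of $-\lambda$ as a Lyapunov exponent of the derivative cocycle on $TM$ over $\mu^{\mathbb N}\otimes\nu$. There are an integer $0\le c\le m(0)$ and numbers $0\le\gamma(\lambda)\le m(\lambda)$, for $\lambda>0$, such that*
$$\dim\nu=c+\sum_{\lambda>0}\gamma(\lambda),\qquad h(\mu,\nu)=\sum_{\lambda>0}\lambda\,\gamma(\lambda).$$

In the setting of [LL1], $m(0)=0$. Maximizing $\sum\gamma(\lambda)$ under the constraints above gives the Lyapunov dimension. So the bound $\dim\nu\le\dim_{\rm LY}$ of [LL1, Theorem 1.4] also holds without discreteness.

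Since $d$ is arbitrary and no irreducibility is assumed, exact dimensionality also follows on any manifold equivariantly embedded in the projective space of a representation. Examples are flag varieties of real semisimple algebraic groups, and affine space.

Theorem A is a special case of a result that allows dependence.

**Setting.** Let $T$ be an invertible ergodic measure-preserving transformation of a standard Borel probability space $(\Omega,\mathbf P)$. Let $a_n=a_0\circ T^n$ take values in a standard Borel space. Write
$$a=(a_n)_{n\in\mathbb Z},\quad a^+=(a_n)_{n\ge0},\quad a^-=(a_n)_{n<0},\quad a_k^+=(a_0,\dots,a_{k-1}),\quad a_k^-=(a_{-k},\dots,a_{-1}).$$
Let $V$ be a Euclidean space and let $g_n=\rho(a_n)\in GL(V)$, with $\rho$ Borel and $\mathbf E|g_0|<\infty$. Let $x:\Omega\to\mathbb P(V)$ be a random line with
$$x\circ T=g_0x .$$
We do not assume that $x$ is a function of $a$.

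Let $\chi_1>\dots>\chi_s$ be the distinct Lyapunov exponents, and $V=E_1\oplus\dots\oplus E_s$ the Oseledets splitting. Put
$$S_j=E_j\oplus\dots\oplus E_s,\qquad U_j=E_1\oplus\dots\oplus E_j,\qquad S_{s+1}=U_0=0 .$$
Then $S_j$ is a function of $a^+$ and $U_j$ is a function of $a^-$. By Birkhoff's theorem, the forward and backward growth rates along $x$ equal the same constant. Hence $x\subset E_p$ a.s. for a fixed index $p$. With $I$ denoting conditional mutual information, define
$$\kappa_j=I(a_{-1};\,x+S_{j+1}\mid a^+,\,x+S_j)\ \ (j\ge p),\qquad \kappa_j=I(a_0;\,x+U_{j-1}\mid a^-,\,x+U_j)\ \ (j<p),$$
$$\delta^+=\sum_{j>p}\frac{\kappa_j}{\chi_p-\chi_j},\qquad \delta^-=\sum_{j<p}\frac{\kappa_j}{\chi_j-\chi_p}.$$

**Theorem B.** *The numbers $\kappa_j$ are finite, and there is an integer $c\ge0$ with the following properties.*

1. *The conditional laws of $x$ given $a$, given $a^+$ and given $a^-$ are a.s. exact dimensional, of dimensions $c$, $c+\delta^+$ and $c+\delta^-$ respectively.*
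2. *The law $\nu$ of $x$ has lower local dimension at least $c+\delta^++\delta^-$ almost everywhere.*
3. *$\nu$ is exact dimensional, with $\dim\nu=c+\delta^++\delta^-$, under either of these hypotheses:*
   * **(H1)** *The law of $(a^-,a^+)$ is absolutely continuous with respect to the product of its two marginals.*
   * **(H2)** *$I(a_{-1};a^+)<\infty$, and there are $\alpha>0$ and functions $x^{(k)}$ of $(a_k^-,a_k^+)$ with $\operatorname{dist}(x,x^{(k)})\le e^{-\alpha k+o(k)}$ a.s.*

Hypothesis (H1) holds for all i.i.d. sequences and all stationary countable-state Markov chains. The condition $I(a_{-1};a^+)<\infty$ holds for all i.i.d. sequences, and whenever $a_0$ has finite Shannon entropy.

**Corollary C.** *Let $(g_n)$ be a stationary ergodic process in $GL_d(\mathbb R)$ with $\mathbf E|g_0|<\infty$ and $I(g_0;g_1,g_2,\dots)<\infty$. Then the joint law of any finite collection of sums of Oseledets subspaces is exact dimensional.*

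Section 6 shows that the hypotheses cannot be dropped. In particular, Theorem A fails under every moment condition of sublinear order.

Our results concern projective actions and do not contain the nonlinear theorems of [BRH, BL]. The finite-entropy, hyperbolic case of Theorem B and Corollary C overlaps with [F, BRH, BL], and we claim no novelty for that case.

### 1.3 Method and credit

Working one exponent at a time is the scheme of [LY, F, R, LL1]. Lemma 3 below appears in [LL1] for i.i.d. products. Lemma 4 adapts the telescoping arguments of [HS, Le, F], and its case $j=p$ is Ledrappier's invariance principle [L].

In [LL1], discreteness is used to count cylinders in the upper bound for the dimension. The main new step is to replace that count by an almost sure data-processing inequality, Lemma 1(b), which is valid for arbitrary alphabets. Zero exponents are handled by the same inequality together with theorems on stabilizers of measures [Z].

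The lower bound in Section 4 is a pointwise, geometric version of an entropy inequality of Kaced, Romashchenko and Vereshchagin [KRV]. Lemma 7 is a form of the generalized Shannon–McMillan–Breiman theorem [B].

## 2. Pointwise information

All random variables take values in standard Borel spaces. If $X$ takes countably many values, put
$$J(X\mid Z)=-\log\mathbf P(X=q\mid Z)\big|_{q=X}\ \ge0 .$$
For every measurable $f\ge0$,
$$\mathbf E\big[f(X,Z)\,e^{J(X\mid Z)}\big]=\mathbf E\sum_{q:\ \mathbf P(X=q\mid Z)>0}f(q,Z).\tag{2.1}$$

For probabilities $P$ and $P'$, let $dP'/dP$ be the density of the part of $P'$ that is absolutely continuous with respect to $P$. We use the following standard fact.

**(M)** Along an increasing generating sequence of $\sigma$-algebras, the densities $dP'/dP$ of the restricted measures form a nonnegative $P$-supermartingale, which converges $P$-a.s. to $dP'/dP$.

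Let $X,Y,Z$ be arbitrary, and let $P$ be their joint law. Let $P'$ be the law with the same $(X,Z)$- and $(Y,Z)$-marginals under which $X$ and $Y$ are conditionally independent given $Z$. The *information density* (see [P]) is
$$i(X;Y\mid Z)=-\log\frac{dP'}{dP}(X,Y,Z)\in(-\infty,+\infty].$$
It is symmetric in $X$ and $Y$, and $\mathbf E\,e^{-i(X;Y\mid Z)}\le1$. In particular its negative part is integrable. Its mean is $I(X;Y\mid Z)\in[0,\infty]$, which vanishes exactly when $X$ and $Y$ are conditionally independent given $Z$. A constant $Z$ is omitted from the notation.

Disintegrating over $(Y,Z)$ gives
$$i(X;Y\mid Z)=-\log\frac{d\,\mathrm{Law}(X\mid Z)}{d\,\mathrm{Law}(X\mid Y,Z)}(X).\tag{2.2}$$
By this and symmetry, $i(X;Y\mid Z)$ depends only on the $\sigma$-algebras generated by $Z$, $(X,Z)$ and $(Y,Z)$. For countable-valued $X$, (2.2) reads
$$i(X;Y\mid Z)=J(X\mid Z)-J(X\mid Y,Z)\le J(X\mid Z).\tag{2.3}$$
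For general $X$, by (2.2) and (M), $i(X;Y\mid Z)$ is the a.s. limit of the differences in (2.3) along refining finite partitions of the range of $X$. This gives the chain rule, with the value $+\infty$ allowed:
$$i(X;Y,W\mid Z)=i(X;Y\mid Z)+i(X;W\mid Y,Z).\tag{2.4}$$

For sequences of random variables, write $u_n\lesssim v_n$ if $u_n\le v_n+o(n)$ almost surely. Write $u_n\approx v_n$ if also $v_n\lesssim u_n$. Markov's inequality and the Borel–Cantelli lemma give
$$R_n\ge0,\quad\sup_n\mathbf ER_n<\infty\quad\Longrightarrow\quad\log R_n\lesssim0.\tag{2.5}$$

**Lemma 1.** *Let $X_n,Y_n,Z_n,W_n$ be any sequences of random variables.*

*(a) $i(X_n;Y_n\mid Z_n)\gtrsim0$.*

*(b) If the $X_n$ are countable-valued, then*
$$i(X_n;Y_n\mid Z_n)\ \lesssim\ i(W_n;Y_n\mid Z_n)+i(X_n;Y_n\mid W_n,Z_n)\ \le\ i(W_n;Y_n\mid Z_n)+J(X_n\mid W_n,Z_n).$$

*Proof.* For (a), apply (2.5) to $e^{-i}$. For (b), expand $i(X_n,W_n;Y_n\mid Z_n)$ in two ways by (2.4):
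$$i(X_n;Y_n\mid Z_n)+i(W_n;Y_n\mid X_n,Z_n)=i(W_n;Y_n\mid Z_n)+i(X_n;Y_n\mid W_n,Z_n).$$
Apply (a) to the second term on the left, and (2.3) to the second term on the right. ∎

Give $\mathbb P(V)$ the metric $\operatorname{dist}(y,z)=\sin\angle(y,z)$. Sending a line to $2^{-1/2}$ times its orthogonal projector embeds $\mathbb P(V)$ isometrically in some $\mathbb R^D$. For each $n$, tile $\mathbb R^D$ by a grid of half-open cubes of diameter $e^{-n}$. Let $[y]_n$ be the cube containing $y$. Balls are closed.

**Lemma 2.** *Let $y$ be a random point of $\mathbb P(V)$.*

*(a) If $z_n$ is a function of $Z_n$ and $\operatorname{dist}(y,z_n)\le e^{-n+o(n)}$ a.s., then $J([y]_n\mid Z_n)\approx0$.*

*(b) If $\eta_Z=\mathrm{Law}(y\mid Z)$, then $J([y]_n\mid Z)\approx-\log\eta_Z(B(y,e^{-n}))$.*

*Proof.* (a) Fix $\varepsilon>0$. Let $f(Q,Z_n)=e^{-D\varepsilon n}$ if the cube $Q$ meets $B(z_n,e^{-n+\varepsilon n})$, and $f=0$ otherwise. The sum in (2.1) is bounded uniformly in $n$. Almost surely $[y]_n$ meets this ball for all large $n$. So (2.5) gives $J([y]_n\mid Z_n)\lesssim D\varepsilon n$. Let $\varepsilon\to0$.

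(b) Let $Q^*$ be the closed $e^{-n}$-neighbourhood of $Q$, so that $[y]_n\subset B(y,e^{-n})\subset[y]_n^*$. The sets $Q^*$ have bounded overlap. Apply (2.1) and (2.5) with $f(Q,Z)=\eta_Z(Q^*)$. ∎

Thus the lower and upper local dimensions of $\eta_Z$ at $y$ are the liminf and limsup of $J([y]_n\mid Z)/n$.

## 3. Conditioning on the future

We work in the setting of Theorem B. Put
$$X_n=[x]_n,\qquad A_k=g_{-1}\cdots g_{-k},\qquad\lambda_j=\chi_p-\chi_j .$$
All quotient spaces carry their quotient Euclidean norms.

By Oseledets' theorem, almost surely all singular values of $A_k:E_j\circ T^{-k}\to E_j$ are $e^{k\chi_j+o(k)}$. Also, the projectors of the splitting at $T^{-k}\omega$ have norms $e^{o(k)}$. Consequently:

* **(O1)** The restriction of $A_k$ to $S_j\circ T^{-k}$ has norm $e^{k\chi_j+o(k)}$.
* **(O2)** The induced map $(S_j/S_{j+1})\circ T^{-k}\to S_j/S_{j+1}$ has all singular values $e^{k\chi_j+o(k)}$.
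* **(O3)** For $p<j\le s+1$, the induced map of lines $((x+S_j)/S_j)\circ T^{-k}\to(x+S_j)/S_j$ has norm $e^{k\chi_p+o(k)}$.

For $p-1\le j\le s$, let
$$\xi_j=(a^+,\ x+S_{j+1}).$$
Then $\xi_{j-1}$ is a function of $\xi_j$. The variable $\xi_{p-1}$ generates the same $\sigma$-algebra as $a^+$, and $\xi_s=(a^+,x)$.

For $j\ge p$, let $y_j\in\mathbb P(V)$ be the orthogonal projection of $x$ to $S_{j+1}^\perp\cong V/S_{j+1}$. Then $\xi_j$ and $(a^+,y_j)$ generate the same $\sigma$-algebra. Since $(x+S_{j+1})\circ T^{-k}=A_k^{-1}(x+S_{j+1})$, we have
$$\sigma(\xi_j,a_k^-)=\sigma(\xi_j\circ T^{-k})\qquad(p-1\le j\le s).\tag{3.1}$$

**Lemma 3.** *For $j\ge p$, let $\phi_j=i(a_{-1};\xi_j\mid\xi_{j-1})$. Then*
$$i(a_k^-;\xi_j\mid\xi_{j-1})=\sum_{l=0}^{k-1}\phi_j\circ T^{-l}.$$
*Hence $\frac1k\,i(a_k^-;\xi_j\mid\xi_{j-1})\to\kappa_j\in[0,\infty]$ a.s.*

*Proof.* By (2.4), the left side is $\sum_{l<k}i(a_{-l-1};\xi_j\mid\xi_{j-1},a_l^-)$. By (3.1) and stationarity, the $l$-th term is $\phi_j\circ T^{-l}$. Since $\mathbf E\phi_j=\kappa_j$, Birkhoff's theorem gives the limit. ∎

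**Lemma 4.** *For $j\ge p$, let $\eta_\omega=\mathrm{Law}(y_j\mid\xi_{j-1})$. Let $\underline d_j(\omega)$ be the lower local dimension of $\eta_\omega$ at $y_j(\omega)$. Then $\kappa_j\le\lambda_j\underline d_j$ a.s. In particular $\kappa_j<\infty$ and $\kappa_p=0$.*

*Proof.* **Step 1: the fibres.** The measure $\eta_\omega$ is carried by the following metric space $F_\omega$, which is determined by $\xi_{j-1}$.

* If $j=p$, let $F_\omega=\mathbb P(S_p/S_{p+1})$ with the sine metric.
* If $j>p$, let $F_\omega$ be the set of lines in $V/S_{j+1}$ that project onto the line $\bar x=(x+S_j)/S_j$. Such a line is the image of a unique linear section $\bar x\to V/S_{j+1}$. So $F_\omega$ is an affine space over the Euclidean space $\operatorname{Hom}(\bar x,S_j/S_{j+1})$, and we use this Euclidean metric.

In both cases $F_\omega$ is isometric to a subset of $\mathbb R^D$. Its metric is locally bi-Lipschitz equivalent to $\operatorname{dist}$, so local dimensions are unchanged. In this proof, balls are taken in $F_\omega$.

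For $N\ge1$, $A_N^{-1}$ induces a bijection $F_\omega\to F_{T^{-N}\omega}$ that sends $y_j$ to $y_j\circ T^{-N}$. Let $C_N$ be the map in (O2), and $b_N$ the norm in (O3). The bijection is Lipschitz with constant
$$L_N=(\|C_N\|\,\|C_N^{-1}\|)^2\ \text{ if }j=p,\qquad L_N=b_N\|C_N^{-1}\|\ \text{ if }j>p .$$
The first value follows from $\sin\angle(v,w)=\|v\wedge w\|/(\|v\|\|w\|)$. In the second case the bijection is affine, with linear part $\varphi\mapsto A_N^{-1}\varphi A_N$.

We have $\log L_N=N\lambda_j+o(N)$ a.s., and $|\log L_N|\le4\sum_{l=1}^N|g_{-l}|$. By uniform integrability, $\ell_N=1+\log^+L_N$ satisfies
$$\ell_N/N\to\lambda_j\quad\text{in }L^1.\tag{3.2}$$

**Step 2: a recursion.** Fix $N$. By (3.1), the law of $y_j$ given $(\xi_{j-1},a_N^-)$ is $\eta'_\omega=A_N\eta_{T^{-N}\omega}$. Define
$$f(\omega,t)=-\log\eta_\omega(B(y_j,e^{-t}))\ge0,\qquad\psi(\omega,t)=\log\frac{\eta'_\omega(B(y_j,e^{-t}))}{\eta_\omega(B(y_j,e^{-t}))}.$$
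The Lipschitz bound gives, almost surely and for all $t\in\mathbb R$,
$$f(\omega,t)\ge\psi(\omega,t)+f\big(T^{-N}\omega,\ t-\ell_N(\omega)\big).\tag{3.3}$$

We recall Besicovitch's theorems [Ma, Chapter 2]. For probabilities $\eta,\eta'$ on $\mathbb R^D$, the ratio $\eta(B(y,r))/\eta'(B(y,r))$ tends to $\frac{d\eta}{d\eta'}(y)$ as $r\to0$, for $\eta'$-a.e. $y$. Its supremum over $r$ exceeds $u$ on a set of $\eta'$-measure at most $C(D)/u$.

Apply these conditionally on $(\xi_{j-1},a_N^-)$, and use (2.2). We get
$$\lim_{t\to\infty}\psi(\cdot,t)=\Phi_N:=i(a_N^-;\xi_j\mid\xi_{j-1})\ \text{ a.s.},\qquad\mathbf P\big(\inf_t\psi(\cdot,t)<-u\big)\le C(D)e^{-u}.$$
So $\psi_R=\inf_{t\ge R}\psi(\cdot,t)$ has integrable negative part, and $\psi_R\uparrow\Phi_N$ as $R\to\infty$.

**Step 3: iteration.** Put $t_k=R+\sum_{l<k}\ell_N(T^{-lN}\omega)$. Iterating (3.3) $k$ times gives
$$f(\omega,t_k)\ge\sum_{l<k}\psi_R(T^{-lN}\omega).$$
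Let $\mathcal I_N$ be the $\sigma$-algebra of $T^N$-invariant sets. Then $t_k/k\to\mathbf E(\ell_N\mid\mathcal I_N)\in[1,\infty)$, so $t_{k+1}/t_k\to1$. Since $f$ is monotone in $t$, we have $\underline d_j=\liminf_kf(\cdot,t_k)/t_k$. Birkhoff's theorem now gives
$$\underline d_j\ \mathbf E(\ell_N\mid\mathcal I_N)\ge\mathbf E(\psi_R\mid\mathcal I_N).$$
As $R\to\infty$, the right side increases to $\mathbf E(\Phi_N\mid\mathcal I_N)$. This equals $N\kappa_j$, because $\sum_{l<k}\Phi_N\circ T^{-lN}=\Phi_{kN}$ by Lemma 3. Therefore
$$\kappa_j\le\underline d_j\ \mathbf E(\ell_N/N\mid\mathcal I_N).$$
By (3.2), the last factor tends to $\lambda_j$ a.s. along a subsequence. Since $\underline d_j\le\dim V$ a.s., the lemma follows. ∎

The next lemma identifies the neutral contribution. It uses two facts from [Z, §§3.1–3.2].

* The orbits of $PGL(V)$ on the space of probability measures on $\mathbb P(V)$ are locally closed.
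* The stabilizer of such a measure is a real algebraic group. Hence its orbits in $\mathbb P(V)$ are locally closed.

**Lemma 5.** *There is an integer $c\ge0$ such that, almost surely, $\nu_\omega=\mathrm{Law}(x\mid a)$ has a smooth positive density on a $c$-dimensional submanifold of $\mathbb P(E_p)$. Consequently*
$$J(X_n\mid a)\approx cn\approx J([y_p]_n\mid a).$$

*Proof.* When orbits are locally closed, they are separated by countably many invariant open sets, namely the saturations of the members of a countable base. By ergodicity, a random point whose orbit is $T$-invariant then lies a.s. in one fixed orbit.

Since $\nu_{T\omega}=g_0\nu_\omega$, almost all $\nu_\omega$ lie in the orbit of one measure $\theta$. Let $H$ be its stabilizer. A Borel section of $PGL(V)\to PGL(V)/H$ gives a function $\beta$ of $a$, with values in $PGL(V)$, such that $\nu_\omega=\beta\theta$.

The point $z=\beta^{-1}x$ has law $\theta$. Also $z\circ T\in Hz$, because $(\beta\circ T)^{-1}g_0\beta\in H$. So $\theta$ is carried by a single $H$-orbit. This orbit is locally closed, hence an embedded submanifold, say of dimension $c$. The invariant measure $\theta$ has a smooth positive density on it.

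Finally, given $a$, the map $x\mapsto y_p$ is a diffeomorphism of $\mathbb P(E_p)$ onto its image. Apply Lemma 2(b). ∎

We can now add the dimensions.

**Proposition 6.**
$$J(X_n\mid\xi_{j-1})-J(X_n\mid\xi_j)\approx\begin{cases}n\kappa_j/\lambda_j,&j>p,\\ nc,&j=p.\end{cases}$$

*Proof.* By (2.3), the left side is $i(X_n;\xi_j\mid\xi_{j-1})$.

**Lower bound.** Choose a point of $\mathbb P(V)$ in each cube that meets $\mathbb P(V)$. Projection to $S_{j+1}^\perp$ is determined by $a^+$ and is Lipschitz near $x$. Projecting the chosen point of $X_n$ therefore approximates $y_j$ within $O_\omega(e^{-n})$. By Lemma 2(a), $J([y_j]_n\mid X_n,\xi_{j-1})\approx0$. Lemma 1(b), with $W_n=X_n$, then gives
$$J([y_j]_n\mid\xi_{j-1})=i([y_j]_n;\xi_j\mid\xi_{j-1})\lesssim i(X_n;\xi_j\mid\xi_{j-1}).$$
If $j>p$, the left side is $\gtrsim n\kappa_j/\lambda_j$ by Lemmas 2(b) and 4. If $j=p$, it is $\gtrsim J([y_p]_n\mid a)\approx nc$ by Lemmas 1(a) and 5.

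**Upper bound for $j>p$.** Let $k=\lceil n/\lambda_j\rceil$ and $z_n=A_k(y_{j-1}\circ T^{-k})$. By (3.1), $z_n$ is a function of $(a_k^-,\xi_{j-1})$.

Write a unit vector of $x\circ T^{-k}$ as $v=u+w$, with $w\in S_j\circ T^{-k}$ and $u$ orthogonal to this space. Then $A_kv$ spans $x$, $A_ku$ spans $z_n$, and $\|w\|\le1$. By (O1) and (O3),
$$\operatorname{dist}(x,z_n)\le\frac{\|A_kw\|}{\|A_kv\|}\le e^{-k\lambda_j+o(k)}=e^{-n+o(n)}.$$
So $J(X_n\mid a_k^-,\xi_{j-1})\approx0$ by Lemma 2(a). Lemma 1(b), with $W_n=a_k^-$, and Lemma 3 give
$$i(X_n;\xi_j\mid\xi_{j-1})\lesssim i(a_k^-;\xi_j\mid\xi_{j-1})\approx n\kappa_j/\lambda_j .$$

**Upper bound for $j=p$.** By Lemmas 3 and 4, $I(a_k^-;\xi_p\mid a^+)=k\kappa_p=0$ for every $k$. So $a^-$ and $\xi_p$ are conditionally independent given $a^+$. Lemma 1(b), with $W_n=a^-$, gives
$$i(X_n;\xi_p\mid a^+)\lesssim J(X_n\mid a)\approx nc.\qquad∎$$

**Proof of Theorem B(1).** Since $J(X_n\mid\xi_s)=0$, summing Proposition 6 gives
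$$J(X_n\mid a^+,\,x+S_{p+1})\approx n\delta^+,\qquad J(X_n\mid a^+)\approx n(c+\delta^+).\tag{3.4}$$
Now reverse time, replacing $(T,a_n,g_n)$ by $(T^{-1},a_{-n-1},g_{-n-1}^{-1})$. This preserves the setting, the line $x$ and the number $c$, and it exchanges the filtrations $S$ and $U$. Hence $\kappa_j<\infty$ also for $j<p$, and
$$J(X_n\mid a^-,\,x+U_{p-1})\approx n\delta^-,\qquad J(X_n\mid a^-)\approx n(c+\delta^-).\tag{3.5}$$
Conclude by Lemmas 2(b) and 5. ∎

## 4. The unconditional law

**Proof of Theorem B(2).** Put $W=x+U_{p-1}$ and $\zeta=(a^-,W)$. By (3.4) and (3.5), it suffices to show that
$$J(X_n\mid a^+)+J(X_n\mid\zeta)\lesssim J(X_n).\tag{4.1}$$
The reason this holds is that $x$ is the transverse intersection $S_p\cap W$.

Let $K$ be a closed ball in the Grassmannian containing $S_p$, and let $b\in\mathbb N$. Let $G$ be the event that every $S\in K$ is complementary to $U_{p-1}$, with the projector $\pi_S$ onto $S$ along $U_{p-1}$ having norm at most $b$. This event depends only on $a^-$. Countably many events $G\cap\{S_p\in K\}$ cover almost all of $\Omega$, so it is enough to prove (4.1) on one of them.

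For a cube $Q$ of the $n$-th grid, put
$$q(Q)=\mathbf P\big(S_p\in K,\ \mathbb P(S_p)\cap Q\ne\emptyset\big).$$
Note that $q(X_n)>0$ a.s. on $\{S_p\in K\}$.

First apply (2.1) with $Z=a^+$ and $f(Q,a^+)=1_{\{S_p\in K\}}\mathbf P(X_n=Q)/q(Q)$, taking $f=0$ if $q(Q)=0$. Only cubes meeting $\mathbb P(S_p)$ contribute, so the right side is at most $\sum_Q\mathbf P(X_n=Q)=1$. By (2.5),
$$J(X_n\mid a^+)-\log q(X_n)\lesssim J(X_n)\quad\text{on }\{S_p\in K\}.\tag{4.2}$$

Next apply (2.1) with $Z=\zeta$ and $f(Q,\zeta)=1_G\,q(Q)$. Only cubes meeting $\mathbb P(W)$ contribute, and
$$\sum_{Q\cap\mathbb P(W)\ne\emptyset}q(Q)=\int_K\#\{Q:\ Q\text{ meets both }\mathbb P(S)\text{ and }\mathbb P(W)\}\ d\,\mathrm{Law}(S_p)(S).$$
Suppose $G$ holds and $Q$ meets both sets. Then there are a unit vector $v\in S$ and a vector $w\in W$ with $\|v-w\|\le e^{-n}$. Hence $\|v-\pi_Sw\|\le be^{-n}$. Since $\pi_SW$ is a line, $Q$ meets the ball of radius $be^{-n}$ around the point $\pi_SW\in\mathbb P(V)$. The number of such cubes is bounded in terms of $b$ and $D$. By (2.5),
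$$J(X_n\mid\zeta)+\log q(X_n)\lesssim0\quad\text{on }G.\tag{4.3}$$
Adding (4.2) and (4.3) proves (4.1). ∎

**Lemma 7.** *If $I(a_{-1};a^+)<\infty$, then $i(a_k^-;a^+)=o(k)$ and $i(a_k^+;a^-)=o(k)$ a.s.*

*Proof.* By Lemma 1(a), only upper bounds are needed. Put
$$f_l=i(a_{-1};a^+\mid a_l^+)=i(a_{-1};a^+)-i(a_{-1};a_l^+).$$
By (M), $e^{-i(a_{-1};a_l^+)}$ is a nonnegative supermartingale converging to $e^{-i(a_{-1};a^+)}>0$. So $f_l\to0$ a.s. By the maximal inequality for supermartingales, $f_L^*=\sup_{l\ge L}f_l$ is integrable. It decreases to $0$, so $\mathbf Ef_L^*\to0$.

The chain rule gives $i(a_k^-;a^+)=\sum_{l<k}f_l\circ T^{-l}$. Birkhoff's theorem then yields $\limsup_k\frac1k\,i(a_k^-;a^+)\le\mathbf Ef_L^*$ for every $L$. This proves the first claim.

By the chain rule and stationarity,
$$I(a_{-1};a_k^+)=\sum_{l=1}^kI(a_0;a_l\mid a_1,\dots,a_{l-1})=I(a_0;a_k^-).$$
Mutual information is continuous along increasing $\sigma$-algebras [P], so $I(a_0;a^-)=I(a_{-1};a^+)<\infty$. The second claim follows by reversing time. ∎

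**Proof of Theorem B(3).** We have $J(X_n)=J(X_n\mid a^+)+i(X_n;a^+)$. By (3.4) and part (2), it suffices to prove that $i(X_n;a^+)\lesssim n\delta^-$.

Under (H1), $i(a^-;a^+)$ is a.s. finite. Lemma 1(b), (3.5) and Lemma 5 give
$$i(X_n;a^+)\lesssim i(a^-;a^+)+J(X_n\mid a^-)-J(X_n\mid a)\approx n\delta^- .$$

Under (H2), $x$ is a function of $a$, so $c=0$. Let $k=\lceil n/\alpha\rceil$. By Lemma 2(a), $J(X_n\mid a_k^-,a_k^+)\approx0$. Lemmas 1 and 7 give
$$i(X_n;a^-\mid a_k^-)\lesssim i(a_k^+;a^-\mid a_k^-)=i(a_k^+;a^-)-i(a_k^+;a_k^-)\lesssim0 .$$
By (2.3) this says that $J(X_n\mid a_k^-)\lesssim J(X_n\mid a^-)\approx n\delta^-$. Using Lemmas 1(b) and 7 once more,
$$i(X_n;a^+)\lesssim i(a_k^-;a^+)+J(X_n\mid a_k^-)\lesssim n\delta^-.\qquad∎$$

## 5. Proofs of Theorem A and Corollary C

A product of Grassmannians $\prod_t\mathrm{Gr}(k_t,d)$ embeds smoothly and equivariantly in $\mathbb P(V)$, where $V=\bigotimes_t\Lambda^{k_t}\mathbb R^d$, by the Plücker and Segre maps. The embedding is bi-Lipschitz by compactness. The representation $\rho$ on $V$ satisfies $|\rho(g)|\le(\sum_tk_t)|g|$.

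**Proof of Theorem A.** In this way, regard $M$ as a compact algebraic submanifold of $\mathbb P(V)$. Since $\nu$ is ergodic, $\mu^{\mathbb N}\otimes\nu$ is ergodic for the skew product $(a^+,x)\mapsto((a_{n+1})_{n\ge0},a_0x)$ [K, Chapter I]. Its natural extension is in the setting of Theorem B. There the $a_n$ are i.i.d. with law $\mu$, the point $x$ has law $\nu$, and $(a^-,x)$ is independent of $a^+$.

In particular $\mathrm{Law}(x\mid a^+)=\nu$. By Theorem B(1), $\nu$ is exact dimensional, of dimension $c+\sum_{j>p}\kappa_j/\lambda_j$. Put $\gamma(\lambda_j)=\kappa_j/\lambda_j$ for $j>p$, and $\gamma=0$ elsewhere. Since $\kappa_p=0$ and $\mathrm{Law}(x\mid a_{-1})=a_{-1}\nu$, the chain rule gives
$$\sum_{j>p}\kappa_j=I(a_{-1};x\mid a^+)=I(a_{-1};x)=h(\mu,\nu).$$

It remains to prove the bounds by multiplicities. The derivative cocycle on $T_x\mathbb P(V)=\operatorname{Hom}(x,V/x)$ has exponent $0$ on $\operatorname{Hom}(x,E_p/x)$. It has exponent $-\lambda_j$ on $\operatorname{Hom}(x,E_j)$ for $j\ne p$. The manifold of Lemma 5 lies in $M\cap\mathbb P(E_p)$, so $c\le m(0)$.

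Let $j>p$. Put $Z=\mathbb P(x+S_j)\setminus\mathbb P(S_j)$, and let $\pi:Z\to F_\omega$ be reduction modulo $S_{j+1}$. Both $Z$ and $\pi$ are determined by $\xi_{j-1}$. We have $T_xZ=\operatorname{Hom}(x,S_j)$ and $\ker d_x\pi=\operatorname{Hom}(x,S_{j+1})$. Hence
$$\dim d_x\pi(T_xM\cap T_xZ)=m(\lambda_j)\quad\text{a.s.}$$
Fix a value of $\xi_{j-1}$. Partition the semialgebraic set $M\cap Z$ into finitely many smooth manifolds, on each of which $\pi$ has constant rank. Conditionally almost surely, $x$ lies in a piece where the rank is at most $m(\lambda_j)$. So $\eta_\omega$ is carried by a set of Hausdorff dimension at most $m(\lambda_j)$. By Lemma 4, $\gamma(\lambda_j)\le\underline d_j\le m(\lambda_j)$. ∎

**Proof of Corollary C.** Take $a_n=g_n$, and let $x\in\mathbb P(V)$ represent the given collection of subspaces. We check the approximation condition in (H2). In this proof, $\chi_j,E_j,S_j,U_j$ refer to the original cocycle on $\mathbb R^d$.

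For $j\ge2$, let $S_j^{(k)}$ be spanned by the right singular vectors of $g_{k-1}\cdots g_0$ for its $\dim S_j$ smallest singular values. The remaining singular values are at least $e^{k\chi_{j-1}+o(k)}$, while the norm of the product on $S_j$ is $e^{k\chi_j+o(k)}$. Hence
$$\operatorname{dist}(S_j,S_j^{(k)})\le e^{-k(\chi_{j-1}-\chi_j)+o(k)}.$$
In the same way, functions of $a_k^-$ approximate the $U_j$ exponentially fast. The splitting $E_j=U_j\cap S_j$, and therefore $x$, is a smooth function of the pair of flags on the open set of opposite pairs. So (H2) holds, and Theorem B(3) applies. ∎

## 6. Sharpness

**Proposition 8.** *Let $\Theta:[0,\infty)\to[0,\infty)$ be nondecreasing with $\Theta(t)=o(t)$. There is a probability $\mu$ on $SL_2(\mathbb Z)$ with $\int\Theta(|g|)\,d\mu<\infty$, generating a Zariski dense subgroup, whose stationary measure on $\mathbb P(\mathbb R^2)$ is not exact dimensional.*

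*Proof.* The matrices $u=\begin{pmatrix}1&1\\1&2\end{pmatrix}$ and $v=\begin{pmatrix}1&1\\2&3\end{pmatrix}$ are hyperbolic with no common fixed point, so they generate a Zariski dense group. They map $[0,1]$ onto $[\frac12,\frac23]$ and $[\frac13,\frac25]$, with derivatives in $[\frac1{25},\frac14]$. So if two infinite words in $u,v$ have longest common prefix of length $N$, the points they code are at distance between $25^{-N}/10$ and $4^{-N}$.

Choose integers $1=L_0<L_1<\cdots$ so large that, for $k\ge1$, the numbers $p_k=4^{k^2}/L_k$ satisfy $p_k\le4^{-k}$ and $p_k\Theta(2L_k)\le2^{-k}$. Put $p_0=1-\sum_{k\ge1}p_k$.

One step of the walk is as follows. Choose the length $L=L_k$ with probability $p_k$, and toss an independent fair coin. On heads, take a uniformly random word of length $L$. On tails, take $u^L$. Let $\mu$ be the law of the resulting matrix. Since $|u|,|v|\le2$, the moment condition holds.

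The stationary measure is the law of the point coded by the concatenation $w$ of independent steps. Let $w|_N$ be the prefix of length $N$. It suffices to show that $J(w|_N)/N$ a.s. has liminf $0$ and positive limsup.

Let $\tau_k$ be the index of the first step of length at least $L_k$. Let $R_k$ be the total length of the earlier steps, and $N_k$ the total length including step $\tau_k$. Then
$$\mathbf ER_k=\frac{\sum_{j<k}p_jL_j}{\sum_{j\ge k}p_j}\le k\,4^{1-2k}L_k .$$
So $R_k=o(N_k)$ a.s. The coins are independent of the lengths and $\tau_k\to\infty$. Hence heads and tails each occur at infinitely many of the steps $\tau_k$.

*Heads.* Given all lengths and coins, at least $N_k-R_k$ letters of $w|_{N_k}$ are independent and uniform. By Lemma 1(a), $J(w|_{N_k})\ge(\log2-o(1))N_k$ along these $k$.

*Tails.* The probability of $w|_{N_k}$ is at least the probability of the observed first $\tau_k$ steps. The distribution $(p_j)$ has finite entropy, and $\tau_k\le R_k+1$. By the law of large numbers, $J(w|_{N_k})\le O(\tau_k)+R_k\log2=o(N_k)$ along these $k$. ∎

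**Some restriction on dependence is needed in Corollary C.** Let $R_n$ be i.i.d. rotations of $\mathbb R^2$, and put $g_n=R_{n+1}\operatorname{diag}(2,\frac12)R_n^{-1}$. This process is bounded and 1-dependent. Its unstable direction is $\mathbb RR_0e_1$, which can have any prescribed law.

**The approximation condition in (H2) is needed.** Identify $\mathbb P(\mathbb R^2)$ with $\mathbb R/\mathbb Z$, and let $R$ be the rotation by an irrational $\vartheta$. Take a set $B$ of positive integers that has no density. For $k\in B$, choose $t_k\in(\mathbb Z+\mathbb Z\vartheta)\cap[5^{-k},2\cdot5^{-k}]$. Let $\nu_0$ be the law of $\sum_{k\in B}\varepsilon_kt_k$, where the $\varepsilon_k$ are independent fair bits.

The lower and upper local dimensions of $\nu_0$ are $\log2/\log5$ times the lower and upper densities of $B$. By Besicovitch's theorem, $\nu=\frac13\sum_{j\in\mathbb Z}2^{-|j|}R^j\nu_0$ is therefore not exact dimensional. By Kolmogorov's zero-one law, every $R$-invariant Borel set has $\nu$-measure $0$ or $1$.

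Consider the Metropolis chain that moves from $t$ to $R^{\pm1}t$ with probability $\frac12\min\big(1,\frac{dR^{\mp1}\nu}{d\nu}(t)\big)\ge\frac14$, and otherwise stays at $t$. It is reversible and ergodic for $\nu$. Its increments $a_n=g_n$ take only three values, so $I(a_{-1};a^+)<\infty$. But the law of its position $x$ is $\nu$.
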